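\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\CC{{\mathbb C}}
\newcommand\MM{{\mathbb M}}
\newcommand\NN{{\mathbb N}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\cA{{\mathcal A}}
\newcommand\cF{{\mathcal F}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cR{{\mathcal R}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\Ran{{\RR_{\rm an}}}
\newcommand\Rae{{\RR_{\rm an,exp}}}
\newcommand\Rhyp{{\RR_{\rm hyp}}}
\renewcommand\Re{\operatorname{Re}}
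\renewcommand\Im{\operatorname{Im}}

\begin{document}
\title[O-minimality in the parameters]{Hypergeometric integrals on the line\\ are o-minimal in their parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that one-dimensional Euler--Laplace integrals with real exponents are definable in a single o-minimal structure, up to elementary oscillating factors, as functions of their variables and their unbounded parameters together. This applies to the functions of Gauss, Kummer and Bessel, to Lauricella's $F_D$, and to the $A$-hypergeometric integrals of toric curves.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

For $c>b>0$ and $x<1$, Euler's formula
\begin{equation}
\label{eqn:Euler}
{}_2F_1(a,b;c;x)=
\frac{\int_0^1 t^{b-1}(1-t)^{c-b-1}(1-xt)^{-a}\,dt}{\int_0^1 t^{b-1}(1-t)^{c-b-1}\,dt}
\end{equation}
exhibits the Gauss hypergeometric function as an analytic function of four real arguments. Its local dependence on $(a,b,c)$ is classical. Berkesch, Forsg{\aa}rd and Matusevich~\cite{BFM} studied the same question for $A$-hypergeometric systems, and showed that series solutions are holomorphic along the strata of a locally finite stratification of the parameter space.

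Holomorphy gives no control as the parameters tend to infinity. The saddle points of~\eqref{eqn:Euler} can then approach one another, the endpoints and the singularities, all at unrelated rates, and asymptotic analysis treats these regimes one at a time. We prove a finiteness theorem that covers all of them.

An expansion of the real field is \emph{o-minimal} if every definable subset of $\RR$ is a finite union of points and intervals~\cite{vdD}. Examples are the structure $\Ran$ generated by the restricted analytic functions, and its expansion $\Rae$ by the real exponential~\cite{DM,DMM}. We identify $\CC$ with $\RR^2$.

\begin{definition}
\label{def:family}
An \emph{Euler family} consists of a set $E\subseteq\RR^N$ and, for $y\in E$, a rational one-form $\omega_y$ on $\PP^1$ and a path $\gamma_y\colon[0,1]\to\CC$ avoiding its poles. We require that the $\omega_y$ have bounded degree and real residues, and that $E$, the coefficients of $\omega_y$, and the family $\gamma$ be definable in $\Rae$. Let $\psi_y$ be the primitive of $\omega_y$ along $\gamma_y$ that vanishes at $\gamma_y(0)$. The \emph{integral} of the family is
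\[
I(y)=\int_{\gamma_y}e^{-\psi_y}\,dt .
\]
The family is \emph{nonoscillating} if $\Im\psi_y$ is bounded along $\gamma_y$, uniformly in $y$.
\end{definition}

Up to a constant factor, the integrand is $e^{R(t)}\prod_i(t-t_i)^{s_i}$ with $R$ rational and the $s_i$ real. No bound is imposed on the $s_i$, the $t_i$, the coefficients of $R$, or the endpoints.

\begin{theorem}
\label{thm:main}
The expansion $\Rhyp$ of $\Rae$ by the integrals of all nonoscillating Euler families is o-minimal.
\end{theorem}

A general Euler integral can have infinitely many isolated zeros, as the Bessel function $J_0$ does. Elementary phases are the only obstruction to definability.

\begin{theorem}
\label{thm:oscillating}
The integral of every Euler family is a finite sum
\[
I(y)=\sum_j e^{i\theta_j(y)}f_j(y),
\]
where $\theta_j\colon E\to\RR$ is definable in $\Rae$ and $f_j\colon E\to\CC$ is definable in $\Rhyp$.
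\end{theorem}

\begin{corollary}
\label{cor:classical}
The following functions are definable in $\Rhyp$, jointly in all their real arguments:
\begin{enumerate}
\item ${}_2F_1(a,b;c;x)$ and $F_D(b;a_1,\dots,a_n;c;x_1,\dots,x_n)$, for $c>b>0$ and $x,x_j<1$;
\item ${}_1F_1(b;c;x)$ for $c>b>0$, and $U(a,c,x)$ for $a,x>0$;
\item $K_\nu(x)$ for $x>0$, and $I_\nu(x)$ for $x>0$ and $\nu>-1/2$;
\item the incomplete functions $\Gamma(a,x)$ for $x>0$, and $B(x;a,b)$ for $a>0$ and $0<x<1$.
\end{enumerate}
\end{corollary}

Thus a system of equations and inequalities built by composing these functions has a solution set with finitely many connected components. The unknowns may occur in the parameters as well as in the variables, and the number of components is bounded in families.

If $f_0,\dots,f_k$ are Laurent polynomials in $t$ with fixed supports, then the integral of
\[
e^{f_0}\,t^{\beta_0}f_1^{\beta_1}\cdots f_k^{\beta_k}\,\frac{dt}t
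\]
over a twisted cycle is an $A$-hypergeometric function of their coefficients. The matrices that arise include all those with one row, and those of all projective toric curves~\cite{BFM2}. Theorem~\ref{thm:oscillating} applies to these integrals along any semialgebraic family of compact cycles, for complex coefficients and all $\beta\in\RR^{k+1}$. We do not treat nonreal exponents, or the multiple integrals needed for general $A$.

\subsection{Relation to earlier work}

Subanalytic integrals, and so Euler integrals with fixed rational exponents, are definable in $\Rae$~\cite{CLR}. The same holds for the flat sections of a fixed regular connection with real exponents~\cite{BM}, but not for irregular connections~\cite{EK}. For a fixed real form, $I$ is a Pfaffian function of the endpoint~\cite{Sp}. This argument does not apply to the exponents, since already $\Gamma(a)$ satisfies no algebraic differential equation. Classes of integrals with variable exponents that are stable under integration are described in~\cite{CCRS}.

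The closest result is the theorem of van den Dries and Speissegger~\cite{DS} that multisummable series generate an o-minimal structure. With the exponential, it defines $\Gamma$ on $(0,\infty)$. See~\cite{PS} for complex domains and~\cite{BKKP} for Bessel functions of fixed order. Two features put our integrals outside this theory. Their expansions have to be summed in Stokes directions, and their remainders include terms like $e^{-\nu\log\nu}$, of the level $1^+$ familiar from difference equations~\cite{Im}.

The main new step is Theorem~\ref{thm:quasianalytic}. It shows that formal relations remain true when each integral is taken along its actual path of steepest descent. Its proof combines the exponential torus of Ramis~\cite{MaR}, the factorization of Stokes matrices by phase as in~\cite{KS}, and \'Ecalle's median summation~\cite{Ec}. The Stokes phenomenon was used to prove o-minimality in~\cite{RSS}. We also adapt the Phragm\'en--Lindel\"of arguments of~\cite{Il,MR}, the monomialization of~\cite{Z,RSW}, and Wilkie's use of a valuation inequality~\cite{W1}. As in~\cite{Tr}, the last step is a criterion of Lion~\cite{Li}.

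\subsection*{Outline}
Section~\ref{sec:paths} describes the paths of steepest descent of a degenerating form. Sections~\ref{sec:lateral} and~\ref{sec:median} prove quasianalyticity, first for lateral integrals and then for median ones. Section~\ref{sec:ominimal} contains the proof of Theorem~\ref{thm:main}, and Section~\ref{sec:oscillating} that of Theorem~\ref{thm:oscillating}.

\section{Paths of steepest descent for degenerating forms}
\label{sec:paths}

In this section, we decompose a degenerating form according to its scales, in the spirit of~\cite{BCGGM}. We then compare its paths of steepest descent with two fixed systems of paths.

Let $x=(x_1,\dots,x_k)$ be coordinates at $0\in\CC^k$, and fix $l\le k$. A \emph{monomial} is a Laurent monomial in $x_1,\dots,x_l$. It is \emph{small} if it is holomorphic and nonconstant, and \emph{large} if its inverse is small. Set
\[
\Sigma=\{x\mid |x|<\delta,\ \ x_j\neq0\text{ and }|\arg x_j|<\delta\text{ for }j\le l\}.
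\]
We decrease $\delta$ finitely many times without comment.

\begin{definition}
\label{def:model}
A \emph{model} is a family of nodal curves of genus zero over $(\CC^k,0)$, smooth over $x_1\cdots x_l\ne0$, with disjoint marked sections avoiding the nodes, and with relative meromorphic one-forms $\omega$ and $\eta$ such that the following hold.
\begin{enumerate}
\item Each node $e$ has an equation $zz'=\eps_e$. Here $\eps_e$ is a small monomial, and $z,z'$ are fractional linear coordinates on the smooth fibers.
\item For each component $v$ of the central fiber there are monomials $\lambda_v$ and $\kappa_v$ such that, near $v$ and away from the nodes, $\omega/\lambda_v$ and $\eta/\kappa_v$ have zeros and poles only along marked sections. The restriction $\omega_v$ of $\omega/\lambda_v$ to $v$ has real residues. We call $\lambda_v$ the \emph{scale} of $v$.
\item The scales and $1$ are totally ordered by divisibility. A component of small scale meets no component of large scale and carries no multiple marked pole of $\omega$. All marked points on components of large scale are poles of $\omega$.
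\end{enumerate}
We write $\Sigma_\RR$ for the set of $x\in\Sigma$ at which all residues of $\omega$ are real.
\end{definition}

Given an Euler family, mark the zeros and poles of $\omega_y$, the endpoints of $\gamma_y$, and $0,1,\infty$. We discard the trivial case $\omega_y=0$. After a finite definable partition of $E$, the coincidences and multiplicities of these points are constant. Then $E$ maps to the smooth variety $V$ that parametrizes such configurations together with a leading coefficient for $\omega$.

\begin{lemma}
\label{lemma:models}
There is a compact space $\widetilde V\supseteq V$ with the following property. Near each point in the closure of the image of $E$, the variety $V$ is identified, analytically and definably in $\Ran$, with the polysector $\Sigma$ of a model with fibers $(\PP^1,\omega,dt)$.
\end{lemma}

\begin{proof}
Choose a normal crossings compactification of $V$ that maps to the moduli space of stable marked rational curves, and pull back the universal curve. Use cross ratios as coordinates. Then $\eps_e$, $\lambda_v$ and $\kappa_v$ can be taken from a finite list of invertible functions on $V$, so locally they are monomials times units. Further blowing up makes the $\lambda_v$ and $1$ totally ordered. Let $\widetilde V$ be the real oriented blow-up along the boundary components.

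Near a node or a marked point on $v$, the form $\omega$ is $\lambda_vz^{-n}dz/z$ times a unit, with $n\in\ZZ$. Wherever (3) fails, extract roots of $x_1,\dots,x_l$ and insert a component with coordinate $z\lambda_v^{-1/n}$. Its scale is $1$, and (3) now holds. Finally, rotate the $x_j$ so that their arguments vanish at the given point of $\widetilde V$. The residues of $\omega_v$ are limits of real numbers divided by $\lambda_v$, with $\arg\lambda_v\to0$, so they are real.
\end{proof}

Fix a model and a small $r>0$. A \emph{neck} is a region $|z|,|z'|\le r$ at a node, or a punctured disc $0<|z|\le r$ at a marked pole of $\omega$. In the latter case we set $\eps_e=0$. Removing the necks leaves one compact \emph{core} for each component. Let $v$ be the side of smaller scale, with coordinate $z$. Termwise integration shows that in the neck
\begin{equation}
\label{eqn:neck}
\omega=\lambda_vz^{-n}\cdot\text{unit}\cdot\frac{dz}z,
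\qquad
\psi=\lambda_vz^{-n}g(x,z,z')+\rho_e(x)\log z+\text{const},
\end{equation}
where $n\geq0$, and $g$ and $\rho_e/\lambda_v$ are holomorphic. The other side has scale $\lambda_v\eps_e^{-n}$. If $n>0$, then $g$ is a unit. If $n=0$, we call the neck a \emph{cylinder}, and $\rho_e/\lambda_v$ is a unit with a real value at $0$. In both cases $\rho_e$ is real on $\Sigma_\RR$.

An \emph{exit} is a neck with $n>0$ and $\lambda_v=1$. The \emph{outer part} $O_x$ of a fiber is the union of the exits, the cores of large scale, and the necks attached to these cores. The rest is the \emph{inner part}. The boundary of $O_x$ consists of the circles $|z|=r$ of the exits.

A \emph{trajectory} is a curve on which $\Im\psi$ is constant and $\Re\psi$ increases. By~\eqref{eqn:neck}, each boundary circle is a convex obstacle for the trajectories in $O_x$, and is tangent to them at $2n$ points. Fix a primitive $\psi$ on the universal cover of the punctured fibers over $\Sigma$. A \emph{source} $a$ is the position $z=z_a$ of a tangency point for $x=0$, together with a lift to this cover. An \emph{arc} $a$ is a piece of a lifted circle between consecutive sources, and $z_a$ denotes its first endpoint. Sources and arcs are called \emph{indices}. If $a$ lies on the component $v$, put
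\[
q_a(x)=\psi(z_a)-\log\kappa_v .
\]

We attach two \emph{lateral paths} $P_a^\pm$ to a source $a$, working first on the central fiber. The trajectory from $z_a$ tends to $z=0$. If this is a marked pole, stop. Otherwise, the rule $\arg z'=-\arg z$ selects a trajectory leaving the node on the next component $v$. Follow it to the end of the neck, move by $\pm ih$ in the coordinate $\int\omega_v$, and continue along the trajectory through the new point. Cross any cylinders by the same rule, with no further shift. This \emph{stage} of the path ends at a marked pole, where we stop, or at a node with $n>0$, where we repeat the construction.

Since $\Re\int\omega_v$ is single valued, each trajectory of $\omega_v$ tends to a node or a marked point, and only finitely many tend to a node that is not a pole. A cylinder can be crossed in only one direction, and the dual graph is a tree. Hence there is $h_0>0$ such that, for $0<h\le h_0$, the construction avoids these exceptional trajectories, terminates, and varies continuously with $h$. For $x\in\Sigma$, we join the pieces through the necks with nearly constant $\arg z$. For an arc $a$, let $P^\pm_a$ be the arc itself. The \emph{lateral integrals} are
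\[
H_a^\pm(x)=e^{q_a}\int_{P_a^\pm}e^{-\psi}\eta .
\]

For $x\in\Sigma_\RR$ and a source $a$, let $R_a$ be the trajectory in $O_x$ from the tangency point near $z_a$, followed until it meets the boundary or tends to a pole. We extend it by short boundary paths, so that its finite endpoints are sources. For an arc, set $R_a=P_a^\pm$. Equalities of paths are understood in homology on the universal cover, with ends allowed at poles in directions of decay. They therefore give identities between integrals on all of $\Sigma$.

\begin{proposition}
\label{prop:sweep}
There is a partial order $\prec$ on the indices, with finitely many indices above any given one, for which the following hold.
\begin{enumerate}
\item If $a\prec b$, there are a large monomial $\lambda$ and a set of cylinders $e$ of large scales $\lambda_e$ such that, on $\Sigma$,
\begin{equation}
\label{eqn:weights}
q_b-q_a=\varphi_0+\sum_{j\in J}\varphi_j\log x_j,
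\qquad
\Re(q_b-q_a)\ge c\Big(|\lambda|+\sum_e|\lambda_e\log\eps_e|\Big).
\end{equation}
Here $c>0$, the $\varphi_j/\lambda$ are holomorphic, and $J=J_{ab}$ indexes the variables that occur in $\lambda$ or in these $\eps_e$.
\item For $x\in\Sigma_\RR$ we have $P^\pm_a=\sum_{b\succeq a}R_bN^\pm_{ba}$ with integers $N_{ba}^\pm$, where $N_{aa}^\pm=1$, and $\pm\Im(q_b-q_a)\ge-C$ whenever $N_{ba}^\pm\ne0$.
\item The path $\gamma_y$ of an Euler family over $\Sigma_\RR$ is a sum of inner paths and of terms $n_bR_b$ with $n_b\in\ZZ$. On each path that occurs, $\Im\psi$ stays within $C$ of one of its values on $\gamma_y$.
\end{enumerate}
The constant $C$ is independent of $x$ and $y$, and only finitely many classes of paths and coefficients are needed in each expansion.
\end{proposition}

\begin{proof}
Let $x\in\Sigma_\RR$. Then $\Re\psi$ is single valued and $\omega$ has no zero on $O_x$, so every trajectory reaches the boundary or tends to a pole.

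We first show that trajectories wind boundedly, uniformly in $x$. On a core, $\omega$ has size comparable to $\lambda_v$, and $\Re\psi$ has oscillation $O(\lambda_v)$. So the total length of a trajectory in the core, and in a collar around it, is bounded. This bounds the number of its excursions into necks. In a neck with $n>0$, trajectories are nearly straight lines in the coordinate $z^{-n}$. In a cylinder, $\Im\psi=\rho_e\arg z+O(\rho_e)+\text{const}$, because $\rho_e$ is real. In both cases $\arg z$ varies boundedly, as claimed.

Now let $\gamma$ be a definable path in $O_x$, and flow each of its points forward. As the point moves along $\gamma$, its trajectory varies continuously, with its end sliding on a boundary circle or staying at a pole. The only exceptions occur when the trajectory passes through tangency points $b$, where it gains or loses the pieces $R_b$. Hence $\gamma$ is the difference of the trajectories from its endpoints, plus a combination of boundary paths and of the $R_b$ met by the flow.

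By o-minimality, $\gamma_y$ consists of boundedly many inner and outer pieces, lying in finitely many classes. Extend the outer pieces along the boundary to tangency points, and apply the last paragraph. The flow preserves $\Im\psi$, and $\Im\psi$ varies boundedly on inner paths of bounded winding. This proves (3).

For (2), represent $P_a^\pm$ by a staircase of trajectories, with one vertical step for each stage. These steps fix $\Re\psi$ and increase $\pm\Im\psi$. Flowing the staircase gives the stated expansion. In both (2) and (3), bounded winding leaves only finitely many possibilities for the indices and the classes involved. We fix one choice of coefficients for each.

It remains to prove~\eqref{eqn:weights} for an index $b\ne a$ that occurs in (2). After shrinking $\Sigma$, we may assume that it occurs along a sequence with $x\to0$ and $\arg x_j\to0$. Up to bounded boundary paths, $b$ is reached from $a$ by a route that follows the staircase and then a trajectory. We may take the route in a fixed class. Let $\lambda$ be the largest scale that it visits. By~\eqref{eqn:neck},
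\[
q_b-q_a=\lambda\varphi(x)+\sum_e(\pm\rho_e+n_e)\log(1/\eps_e),
\]
where $\varphi$ is holomorphic, $n_e\in\ZZ$, and the sum is over the crossings of necks. A neck with $n>0$ contributes $o(\lambda)$. Since $\Re\psi$ never decreases on the route, each cylinder contributes with $\pm\rho_e/\lambda_e$ positive at $0$. If a cylinder of scale $\lambda$ is crossed, its term dominates $\lambda\varphi$. Otherwise the route reaches the scale $\lambda$ through a neck with $n>0$, in which $\Re\psi$ gains at least $c|\lambda|$, and so $\Re\varphi(0)>0$. Either way~\eqref{eqn:weights} follows.

Let $\prec$ be the transitive closure of these relations. It still satisfies~\eqref{eqn:weights}. For indices on the same circle, $\Re(q_b-q_a)$ is bounded on $\Sigma_\RR$. So a chain visits each circle at most once, and the proof is complete.
\end{proof}

A \emph{Stokes datum} is a model, a finite set of indices that is upward closed for $\prec$, and a real matrix $S$ with $P^-=P^+S$. We require $S$ to lie in the unipotent group
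\[
U=\{g\mid g_{aa}=1,\ g_{ba}=0\text{ unless }a\preceq b\}.
\]
By Proposition~\ref{prop:sweep}, we can take $S=(N^+)^{-1}N^-$. For $g\in U$, set
\begin{equation}
\label{eqn:Hg}
H^g_a=\sum_bH^+_b\,g_{ba}\,e^{q_a-q_b},\qquad\text{so that }H^1=H^+\text{ and }H^S=H^-.
\end{equation}

\section{Lateral integrals are quasianalytic}
\label{sec:lateral}

In this section, we show that lateral integrals are determined by their expansions along arcs. A \emph{face} is a part of $\overline\Sigma$ where some of $x_1,\dots,x_l$ vanish. By~\eqref{eqn:weights}, for $a\prec b$ each derivative of $e^{q_a-q_b}$ is bounded near $0$, and vanishes there on the faces $x_j=0$ with $j\in J_{ab}$. Here and below, the neighborhood of $0$ may depend on the derivative.

\begin{lemma}
\label{lemma:smooth}
Each derivative $\del^\alpha H_a^\pm$ is bounded on $\Sigma$ near $0$, and extends continuously to the faces. It is an integral $\int e^{-\Psi}\eta_\alpha$ over $P_a^\pm$, where $\Psi=\psi-\psi(z_a)$. On a face, the path ends at its first neck with $\eps_e=0$.
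\end{lemma}

\begin{proof}
Differentiate under the integral sign, holding the coordinate of the exit fixed. At a point of the path, let $\Delta$ be the product of the $|\eps_e|$ over the necks already crossed, times $|z|$ if the point is in a neck. Successive coordinates are related by fractional linear maps whose coefficients have poles only along these $\eps_e$. So~\eqref{eqn:neck} gives
\begin{equation}
\label{eqn:moderate}
\eta_\alpha=O(\Delta^{-K})
\end{equation}
for some $K$, measured against $dz/z$ or against a fixed form on a core. On the other hand, $\Re\Psi$ grows like $|\lambda_vz^{-n}|$ in a neck with $n>0$, and like $|\lambda_v\log z|$ in a cylinder, where $\lambda_v$ is large. Hence for every $N$ we have $e^{-\Psi}=O(\Delta^N)$ near $x=0$. The lemma follows by dominated convergence.
\end{proof}

Let $f(s,u)$ be holomorphic for small $s$ in a thin sector about the positive axis and $u$ in a polydisc, with a uniform asymptotic power series in $s$. Put $\tau=1/s$. An \emph{extension of $f$ with error $B$} is a $C^1$ function $\tilde f$ on a given domain of large values of $\tau$. It is required to be holomorphic in $u$, to have the same expansion uniformly on that domain, and to satisfy
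\[
\del\tilde f/\del\bar\tau=O(e^{-B}),\qquad \tilde f-f=O(e^{-B})\ \text{ for }\tau>0 .
\]

\begin{definition}
\label{def:Q}
The function $f$ is \emph{of class $\cQ^+$} if, for every real $k>0$ and all small $c>0$, there is $c'>0$ such that $f$ has the following extensions:
\begin{itemize}
\item[(E0)] to a full neighborhood of $\tau=\infty$, with error $|\tau|^{c'}$;
\item[(E1)] to $-\frac\pi2-3c<\arg\tau^k<\frac\pi2-c$, with error $c'|\tau|^k\log|\tau|$;
\item[(E2)] to $-\frac\pi2-\frac{3c}{\log|\tau|}<\arg(\tau^k\log\tau)<\frac\pi2-\frac c{\log|\tau|}$, with error $|\tau|^{k+c'}$.
\end{itemize}
The last two domains lie on the Riemann surface of the logarithm. Their mirror images define the class $\cQ^-$.
\end{definition}

Each class is closed under composition with convergent power series, division by $s$ when the expansion allows it, solving nonsingular equations for $u$, and taking Taylor coefficients in $u$. To see this, perform the same operation on the extensions and decrease $c'$.

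\begin{proposition}
\label{prop:Q}
Let $x(s,u)$ be holomorphic at $0$, with $x(0,u)=0$. Suppose that for $j\le l$, either $x_j\equiv0$, or $x_j=s^{m_j}(c_j+O(s))$ with a constant $c_j>0$. Then $(\del^\alpha H^\pm_a)(x(s,u))$ is of class $\cQ^\pm$.
\end{proposition}

\begin{proof}
We may assume that $a$ is a source and that the sign is $+$. Regard the first neck with $\eps_e\equiv0$ as a pole. For (E0), stop the path in the exit at $|z|=|s|^{1/2}$. The integrand there is single valued in $s$, and Taylor's formula gives the expansion in all directions. Only the endpoint depends nonholomorphically on $s$, and there $\Re\Psi\ge c'|\tau|^{1/2}$.

For the other extensions, put $\theta=\arg\tau$. The scale on a stage is $c_0\tau^{k'}(1+O(s))$ with $c_0>0$. We call the integer $k'$ its \emph{order}. The orders increase strictly along the path. For any $\theta$, we can cross a stage by following the trajectory of height $h$ in the cores, and a straight segment in the coordinate $\Psi$ in each cylinder. By~\eqref{eqn:neck}, along this path
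\begin{equation}
\label{eqn:stage}
\Psi=c_0\tau^{k'}\big(b+ih+M(\log\tau-b_1)\big)+O(|\tau|^{k'-1/2}),
\qquad b_0\le b\le b_2,\quad 0\le M\le b_2,
\end{equation}
where the $b_i$ are positive constants and $M=0$ on the first core. This holds even for $h=\log^{-2}|\tau|$, since the path then stays a power of $1/\log|\tau|$ away from the other nodes. For the same reason, $\eta_\alpha$ is bounded on the path by a power of $|\tau|$, as in~\eqref{eqn:moderate}.

We use the stages of order at most $k$, and join consecutive ones by straight segments in $\Psi$. On both domains $|k\theta|\le\pi/2+3c$. So such a segment makes an angle of at most slightly more than $\pi/2$ with the path arriving in the neck, and it stays in the neck if it starts deep enough. On a stage of order $k'<k$, we have $\Re\Psi\ge c'|\tau|^{k'}$ once $c$ and $h$ are small.

On a stage of order $k$, take $h=h_0$ for $\theta<0$ and $h=\log^{-2}|\tau|$ for $\theta\ge0$. The two choices are homotopic. For (E1) use only the first core, and for (E2) use the whole stage. We claim that
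\[
\Re\Psi\ge c'|\tau|^k/\log|\tau|.
\]
If $\theta\ge0$, then $\Re\big(\tau^k(b+ih)\big)$ has this lower bound, and on the domain of (E2) we have $\Re\big(\tau^k(\log\tau-b_1)\big)\ge0$. If $\theta<0$, then
\[
\Re\big(\tau^k(b+ih_0)\big)=|\tau|^k(b\cos k\theta+h_0|\sin k\theta|)\ge c_1|\tau|^k,
\]
with $c_1>0$ independent of small $c$. On the domain of (E2), we also have $\Re\big(\tau^k(\log\tau-b_1)\big)\ge-4c|\tau|^k$. The claim now follows from~\eqref{eqn:stage}.

Let $k'\le k$ be the order of the last core used, with $k'=0$ if there is none. Continue into the next neck along a ray of direction $e^{ik'\theta/2}$ in the coordinate $\Psi$. On this ray $\Re\Psi$ grows linearly and $z$ becomes small. If the neck is a pole, follow the ray to its end. If it is a node with $n>0$, it leads to an order greater than $k$, and we stop when $|\Psi|$ reaches a power of $|\tau|$ slightly above $k$. A cylinder at a node occurs only for (E1) with $k'=k$, and then we stop after a small multiple of $|\tau|^k\log|\tau|$.

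Choose the endpoint smoothly in $\tau$, holomorphically in $u$, and independently of $h$. The resulting integral fails to be holomorphic only through this endpoint, where the integrand has the required size. For $\tau>0$, so does the omitted part of $P^+_a$. Finally, the integral differs from the extension (E0) by $O(\exp(-|\tau|^{c'}))$, so it has the same expansion.
\end{proof}

A function is \emph{flat} if it is $O(s^N)$ for all $N$.

\begin{lemma}
\label{lemma:Watson}
Let $F$ be of class $\cQ^+$ or $\cQ^-$, and let $u(s)$ be a tuple of convergent Puiseux series with $u(0)=0$. If $f(s)=F(s,u(s))$ is flat, then $f=0$.
\end{lemma}

\begin{proof}
We use the following principle. Let $G$ be bounded and $C^1$ on $\Re\zeta\ge R$, with $\bar\del G=O(e^{-B(|\zeta|)})$, where $B(r)/r^{1+\delta}$ is positive and nondecreasing for some $\delta>0$. Suppose that $G=O(e^{-C|\zeta|})$ for every $C$, along a curve tending to infinity within $|\arg\zeta|\le\pi/4$. Then $G=O(e^{-\delta'B})$ along that curve, for some $\delta'>0$.

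To prove it, let $M=\sup_r(Cr-B(r)/2)$ for large $C$. The Cauchy transform $K$ of $e^{C\zeta}\bar\del G$ is $O(e^M)$, uniformly in $C$. The holomorphic function $Ge^{C\zeta}-K$ has exponential type, is bounded on the curve, and is $O(e^{M+CR})$ on the boundary line. By the Phragm\'en--Lindel\"of theorem, it is $O(e^{M+CR})$ everywhere. At a point $\zeta$ of the curve, take $C=\epsilon B(|\zeta|)/|\zeta|$. Then $M\le(2\epsilon)^{1/\delta}C|\zeta|$, and the principle follows for small $\epsilon$.

We may assume that $F\in\cQ^+$. Apply the Cauchy--Pompeiu formula to (E0), in a root of $s$. It shows that $f$ has a Gevrey expansion. This expansion is zero, so $f=O(\exp(-\tau^k))$ on the positive axis for some $k>0$. Let $k$ be the supremum of these exponents, and suppose that it is finite.

The sector of (E1) is a half plane in a variable $\zeta$ with $|\zeta|=|\tau|^{k\pi/(\pi+2c)}$. The principle gives $f=O(\exp(-\delta'\tau^k\log\tau))$. Next define $\zeta$ by
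\[
\tau^k\log\tau=\zeta\,(\log\zeta-3\pi i/2)^{\epsilon},\qquad\epsilon=\frac{6kc}{5\pi}.
\]
A comparison of arguments shows that a half plane $\Re\zeta\ge R$ maps into the domain of (E2). Moreover $|\zeta|$ is comparable to $|\tau|^k(\log|\tau|)^{1-\epsilon}$. So the principle applies again, and gives $f=O(\exp(-\tau^{k''}))$ with $k''>k$, a contradiction.

Hence $k=\infty$. Since $f$ is bounded and holomorphic in a sector, it vanishes.
\end{proof}

\section{Median integrals are quasianalytic}
\label{sec:median}

A path of steepest descent passes above some saddle points and below others, so it is in general not a lateral path. In this section, we show that the corresponding integrals nevertheless satisfy all relations that hold between their expansions.

Let $\cA=\cA_{m,n}$ be the ring of germs at $0$ of real functions of $(X,Y)\in[0,\infty)^m\times\RR^n$ that, for every $N$, are $C^N$ near $0$. A unit is a germ that is nonzero at $0$.

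Fix a Stokes datum and $\xi\in(\cA\otimes\CC)^k$ with $\xi(0)=0$. A pair $a\prec b$ is \emph{live} if $\xi_j\not\equiv0$ for all $j\in J_{ab}$. We call $\xi$ \emph{prepared} if the following hold, where $\gamma$ stands for a nonzero element of $\NN^m$.
\begin{enumerate}
\item For $j\le l$, either $\xi_j\equiv0$, or $\xi_j$ is $X^\gamma$ times a unit that is positive at $0$.
\item For each live pair, the coefficients $\varphi_j(\xi)$ of the logarithms in~\eqref{eqn:weights} are real. Moreover $\Im(q_b-q_a)(\xi)$ either lies in $\cA$ or is $X^{-\gamma}$ times a unit.
\end{enumerate}
In (2), put $\sigma(a,b)=0$ in the first case, and let $\sigma(a,b)=\pm$ be the sign of the unit in the second.

For prepared $\xi$, a pair is live exactly when $e^{q_a-q_b}$ does not vanish on $\xi$. So deleting the other entries is a homomorphism on $U$, and $(\del^\alpha H^g)(\xi)$ depends only on the live entries of $g$. We replace $U$ by this quotient.

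The matrices supported on pairs of one sign form subgroups $U_+$, $U_0$ and $U_-$. If a positively graded nilpotent Lie algebra is a direct sum of graded subalgebras, then induction on the degree shows that each element of its group is uniquely a product of elements of the corresponding subgroups. Thus $S=S_+S_0S_-$, and we define the \emph{median integrals} by
\[
S^\sigma=S_+S_0^{1/2},\qquad H^\sigma=H^{S^\sigma}.
\]
The complex conjugate of a Stokes datum is again one, with $P^+$ and $P^-$ interchanged, $S$ replaced by $S^{-1}$, and the signs reversed. Since $S\,S_-^{-1}S_0^{-1/2}=S^\sigma$, the conjugate of a median integral at $\xi$ is a median integral at $\bar\xi$.

\begin{definition}
\label{def:presentation}
A \emph{presentation} is a tuple $w\in\cA^N$ with $w(0)=0$ that satisfies $N$ real equations
\begin{equation}
\label{eqn:presentation}
\Phi(X,Y,w,h,\bar h)=0 .
\end{equation}
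Here $\Phi$ is analytic at the relevant point, and $h$ is a finite list of functions $(\del^\alpha H^\sigma_a)(\xi)$, possibly from several Stokes data. Each $\xi$ is prepared, and the real and imaginary parts of its nonzero entries are coordinates of $w$. We require the Jacobian determinant of the system with respect to $w$ to be a monomial in $X$ times a unit. Let $\cP_{m,n}$ be the set of germs $c+w_1$, where $c\in\RR$ and $w$ is a presentation.
\end{definition}

\begin{theorem}
\label{thm:quasianalytic}
An element of $\cP_{m,n}$ with zero Taylor series is zero.
\end{theorem}

The proof needs a criterion for the vanishing of a function that contains exponentially small terms. Let $\Lambda$ be a finitely generated subgroup of $s^{-1}\CC[s^{-1}]+s^{-1}\RR[s^{-1}]\log s$. Let $\mu_0=s\log s$, and let $\mu_1,\dots,\mu_r$ have the form
\begin{equation}
\label{eqn:transmonomial}
s^\rho(\log s)^je^{-p},\qquad\rho\in\RR,\ j\in\NN,\ p\in\Lambda,
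\end{equation}
with $\Re p\ge c/|s|$ on a thin sector. No nonempty product of $s$ and the $\mu_i$ equals $1$. By Gordan's theorem, the group that they generate has a homomorphism $\deg$ to $\ZZ$ that is positive on each of them. In particular, the $\mu_i$ can be substituted formally into any power series in $(s,\mu)$.

\begin{lemma}
\label{lemma:formal}
Let $F(s,\mu)$ be of class $\cQ^+$ or $\cQ^-$, with Taylor series $\hat F$. Then $F(s,\mu(s))=0$ if and only if the formal series $\hat F(s,\mu(s))$ is zero.
\end{lemma}

\begin{proof}
Suppose that the formal series is zero, and fix a small $s_0>0$. Substituting $\mu_i=\mu_i(s_0)(s/s_0)^{\deg\mu_i/\deg s}$ in $F$ gives a flat function of $s$. By Lemma~\ref{lemma:Watson} and analyticity, it vanishes on $(0,s_0]$. Its value at $s_0$ is $F(s_0,\mu(s_0))$.

Conversely, suppose that the formal series is nonzero. Write $F=\sum_{p\in\Lambda}F_p$, where $F_p$ collects the finitely many monomials in $\mu_1,\dots,\mu_r$ with exponential factor $e^{-p}$. On a generic ray in the thin sector, $|\Re p|$ grows at least like $1/|s|$ for every nonzero $p\in\Lambda$. This orders $\Lambda$ totally. By Dickson's lemma there is a least $p_0$ with $\hat F_{p_0}(s,\mu(s))\ne0$.

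The terms with $p<p_0$ vanish by the first part of the proof. Again by Dickson's lemma, the sum of the terms with $p>p_0$ is $e^{-p_0}$ times a flat function on the ray. The term $F_{p_0}(s,\mu(s))$ is $e^{-p_0}$ times a function with a nonzero expansion in the $s^\rho(\log s)^j$. Hence $F(s,\mu(s))\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quasianalytic}]
Let $w$ be a presentation with $w_1$ flat. It is analytic where $X_1\cdots X_m\neq0$, so it suffices to show that $w_1$ vanishes near $0$ on every ray in this set. We may thus assume that $w$ depends on one variable $s$, and that the Jacobian determinant is $s^d$ times a unit. Using conjugate data for $\bar h$, we regard~\eqref{eqn:presentation} as a holomorphic system in $w$. Let $U$ and $S$ now denote the products of the groups and of the Stokes matrices over all the arguments $\xi$. For $g\in U$, let $(\Phi_g)$ be the system in which $H^\sigma$ is replaced by $H^g$.

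Take $K$ large, let $w^0$ be the Taylor polynomial of $w$ of order $2K$, and substitute $w=w^0+s^Ku$. Note that $w_1=s^Ku_1$. The arguments $\xi(s,u)$ satisfy the hypothesis of Proposition~\ref{prop:Q}. For a live pair,~\eqref{eqn:weights} gives
\[
q_b-q_a=p_{ab}(s)+\rho_{ab}\log s+(\text{a holomorphic function of }s,\ s\log s,\ u).
\]
Here $\rho_{ab}\in\RR$ and $p_{ab}$ do not depend on $u$, and the $p_{ab}$ generate a group $\Lambda$ as above, with $\Re p_{ab}\ge c/|s|$. The sign $\sigma(a,b)$ is that of $\Im p_{ab}(s)$ for small $s>0$. In particular, \emph{it depends only on $p_{ab}$}.

Let $A(s)$ be the Jacobian matrix along $w(s)$. Choose a polynomial matrix $A'(s)$ with $A'A=s^d+O(s^{d+1})$. Since $H^g-H^+$ is flat, multiplying by $s^{-K-d}A'$ turns $(\Phi_g)$ into an equation $u=O(s)$. By~\eqref{eqn:Hg}, the entry $g_{ba}$ enters only through products $g_{ba}\mu_i$. Here the $\mu_i$ are finitely many functions~\eqref{eqn:transmonomial} with $p=p_{ab}$, which absorb all negative powers of $s$.

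Treat $\mu_0$ and these $\mu_i$ as independent variables, and solve for $u$. The first coordinate of the solution is a function $F^+_g(s,\mu)$ of class $\cQ^+$. Starting from $H^-$ in place of $H^+$, we obtain $F^-_g\in\cQ^-$ with the same Taylor series. Let $u^g(s)$ be the unique small solution of $(\Phi_g)$. Then
\[
u_1^g(s)=F^+_g(s,\mu(s)),\qquad u_1^{Sg}(s)=F^-_g(s,\mu(s)).
\]

Let $Z=\{g\in U\mid u^g_1=0\}$. We must show that $S^\sigma\in Z$. Lemma~\ref{lemma:formal} yields three facts.
\begin{enumerate}
\item $1\in Z$, because $F_1^+$ does not depend on $\mu$ and is flat.
\item $SZ=Z$, because $F_g^+$ and $F_g^-$ have the same Taylor series.
\item $Z$ is stable under the torus $T=\operatorname{Hom}(\Lambda,\CC^*)$, which acts on $U$ by the automorphisms $g_{ba}\mapsto\chi(p_{ab})g_{ba}$. Indeed, this action multiplies the coefficient of $e^{-p}$ in the formal series by $\chi(p)$.
\end{enumerate}
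Thus $\{g\mid gZ=Z\}$ is a $T$-stable subgroup that contains $S$ and is contained in $Z$.

Let $G$ be its subgroup generated by the elements $\chi(S)S^{-1}$ with $\chi\in T$. These form an irreducible constructible set containing $1$, so $G$ is closed and connected~\cite[Proposition~2.2]{Bo}. It is also $T$-stable. Some one-parameter subgroup of $T$ is positive on all the $p_{ab}$, and so contracts $U$ to $1$. Taking the limit shows that $S\in G$.

The Lie algebra of $G$ is a sum of weight spaces for $T$. The sign depends only on the weight, so each of these spaces is tangent to one of $U_+$, $U_0$ and $U_-$. Therefore
\[
G=(G\cap U_+)(G\cap U_0)(G\cap U_-).
\]
By uniqueness of the factorization, $S_+$ and $S_0$ lie in $G$. Hence $S^\sigma\in G\subseteq Z$.
\end{proof}

\section{Nonoscillating integrals are o-minimal}
\label{sec:ominimal}

In this section, we deduce a valuation inequality from Theorem~\ref{thm:quasianalytic}, and use it to prove Theorem~\ref{thm:main}.

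Let $\cR=\cR_{m,n}$ be the set of $f\in\cA_{m,n}$ such that every derivative of $f$ lies in $\cP$, as does its restriction to every face $\{X_j=0\mid j\in J\}$.

\begin{lemma}
\label{lemma:closure}
The rings $\cR_{m,n}$ contain the coordinates. They are closed under differentiation and under the following operations:
\begin{enumerate}
\item composition with convergent power series;
\item substitution of nonconstant monomials in new variables $X'$ for the $X_j$, and of elements of $\cR$ that vanish at $0$ for the $Y_j$;
\item solving $f=0$ for $Y_n$, when $f(0)=0$ and $\del f/\del Y_n$ is a unit;
\item taking real and imaginary parts of $(\del^\alpha H_a^\sigma)(\xi)$, for prepared $\xi\in(\cR\otimes\CC)^k$;
\item division by $X_j$, when the Taylor series is divisible by $X_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $\cP$ is closed under (1)--(4), and under division by a monomial when the quotient lies in $\cA$. In each case, concatenate the presentations and add the defining equations. The new Jacobian determinant is the product of the old ones with a monomial or a unit. For (4), membership in $\cA$ follows from Lemma~\ref{lemma:smooth}.

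The chain rule now gives (1)--(4) for $\cR$. For (4), note that the restriction of a prepared argument to a face is prepared, with the same signs on the pairs that remain live.

In (5), the restriction of $f$ to $X_j=0$ vanishes by Theorem~\ref{thm:quasianalytic}, so $f/X_j\in\cA$. On $X_j=0$, its derivatives are multiples of derivatives of $f$. On the other faces they are elements of $\cP$ divided by powers of $X_j$.
\end{proof}

Let $\MM$ be a nonprincipal ultrapower of $\RR$ over $\NN$, to which all real sets and functions extend. We give it the valuation whose ring consists of the finite elements. A \emph{chart} is a point $(X,Y)\in\MM^{m+n}$ with infinitesimal coordinates, such that the $X_j$ are positive and have $\QQ$-linearly independent valuations. A \emph{refinement} is a new chart, together with a substitution as in Lemma~\ref{lemma:closure}(2) that maps it to the old one.

We use the lemma of Perron and Zariski~\cite{Z}: finitely many infinitesimal monomials in $X$, with rational exponents, become nonconstant monomials with exponents in $\NN$ after a monomial refinement.

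\begin{lemma}
\label{lemma:monomialize}
Given a chart and $f\in\cR$, there is a refinement, with no more variables $Y$, in which $f$ is zero or is a monomial in $X$ times a unit.
\end{lemma}

\begin{proof}
We use induction on $n$. By Theorem~\ref{thm:quasianalytic}, we may assume that $\hat f\ne0$. The exponents of $X$ in $\hat f$ have finitely many minimal elements. After a monomial refinement these are totally ordered, and $f=X^\gamma g$ with $g\in\cR$ and $\hat g(0,Y)\ne0$. This settles $n=0$.

For $n>0$, a linear change of $Y$ gives $\hat g(0,0,Y_n)$ a finite order $d$, and we use a second induction on $d$. If $d>0$, translate $Y_n$ by the solution of $\del^{d-1}g/\del Y_n^{d-1}=0$. Then
\[
\hat g=Y_n^d\cdot\text{unit}+\sum_{i\le d-2}\hat a_iY_n^i,\qquad a_i\in\cR_{m,n-1}.
\]
By the first induction, we may assume that each $a_i$ is zero or a monomial times a unit.

If $Y_n=0$ at the point of the chart, substitute $Y_n=0$. If its valuation is independent of those of $X$, make $\pm Y_n$ a new variable $X$. In both cases $n$ drops. Otherwise, substitute $Y_n=X^\beta(c+Y_n')$ with $c\in\RR\smallsetminus\{0\}$. After a monomial refinement, $g$ is a monomial times some $g'\in\cR$ with $\hat g'(0,0,Y_n')=Q(c+Y_n')$. Here $Q$ is a nonzero polynomial of degree at most $d$ with no term of degree $d-1$. Since $c\ne0$, it vanishes at $c$ to order less than $d$.
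\end{proof}

In particular, an element of $\cR$ that vanishes at the point of a chart vanishes identically after refinement.

Call an $\MM$-point $\xi$ of $\Sigma_\RR$ \emph{central} if its coordinates and the arguments of $\xi_1,\dots,\xi_l$ are infinitesimal. At such a point, set $\sigma(a,b)=0$ if $\Im(q_b-q_a)$ is finite, and let $\sigma(a,b)$ be its sign otherwise. This defines $H^\sigma$ as before.

\begin{proposition}
\label{prop:valuation}
Let $z\in\MM^N$. Suppose that finitely many relations $h=(\del^\alpha H^\sigma_a)(\xi)$ hold, where each $\xi$ is central, and the real and imaginary parts of $h$ and $\xi$ are coordinates of $z$. Let $W$ be an $\Ran$-definable analytic cell of least dimension that contains $z$. Let $L$ be the space of tangent vectors to $W$ at $z$ that satisfy the differentials of these relations. If $r$ coordinates of $z$ have $\QQ$-linearly independent valuations, then $\dim L\ge r$.
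\end{proposition}

\begin{proof}
Start from the chart with $m=0$ in which $Y_j$ is $1/z_j$ if $z_j$ is infinite, and the infinitesimal part of $z_j$ otherwise. After refinement $z=Z(X,Y)$, where each $Z_j$ is zero or a Laurent monomial times a unit.

Apply Lemma~\ref{lemma:monomialize} to the numerators of the $\Im\varphi_j(\xi)$, and then to those of
\[
\Im(q_b-q_a)(\xi)=\Im\varphi_0(\xi)+\sum_j\varphi_j(\xi)\arg\xi_j .
\]
Together with monomial refinements, this makes each $\xi$ prepared, with the given signs. Another refinement makes the given relations hold identically.

By quantifier elimination~\cite{DD}, $W$ is defined by sign conditions on terms built from restricted analytic functions and division. By induction on these terms, we can refine until each one is zero or a Laurent monomial times a unit. Then $Z$ maps a small box with $X_j>0$ into $W$.

The vectors $X_j\,\del Z/\del X_j$ therefore lie in $L$. For the $r$ given coordinates, the matrix $(X_j\,\del\log|Z_i|/\del X_j)$ is infinitely close to the matrix of their exponents, which has rank $r$.
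\end{proof}

We recall the criterion of Lion~\cite{Li}, which rests on Wilkie's theorem of the complement~\cite{W2}.

\begin{theorem}[Lion]
\label{thm:Lion}
For each $n$, let $\cF_n$ be an algebra of real analytic functions on $\RR^n$ that contains the affine functions. Suppose that this family is closed under partial derivatives, composition with affine maps, and inversion of functions without zeros. If every $f\in(\cF_n)^n$ has finitely many nonsingular zeros, then the family generates an o-minimal structure.
\qed
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cF_n$ consist of the analytic functions $f$ on $\RR^n$ such that, near each $p\in\MM^n$,
\begin{equation}
\label{eqn:local}
f(y)=\Phi\big(y,h_1(\xi^1(y)),\dots,h_m(\xi^m(y))\big).
\end{equation}
Here $\Phi$ and the $\xi^i$ are analytic maps on open sets, definable in $\Rae$, each $\xi^i(p)$ is central for some Stokes datum, and $h_i$ is a derivative of a corresponding median integral. This family has the closure properties of Theorem~\ref{thm:Lion}, and the structure that it generates expands $\Rae$. We show that it defines the nonoscillating integrals, and then that it satisfies the finiteness condition.

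\smallskip
\emph{Step 1.} Consider a nonoscillating family. By analytic cell decomposition~\cite{DM} and definable triviality, we may assume that $E=\RR^n$, that $E$ maps analytically to $V$, and that the class of $\gamma_y$ is locally constant. Then $I$ is analytic.

Given $p\in\MM^n$, take the model of Lemma~\ref{lemma:models} at the limit of $p$ in $\widetilde V$. The image $x(p)$ is central. Apply Proposition~\ref{prop:sweep} there, and let $S=(N^+)^{-1}N^-$. By part (2), we can write $(N^+)^{-1}=A_+A_0$ and $N^-=B_0B_-$, where the subscripts indicate the subgroups of $U$. Then $S_+=A_+$, and
\[
R=P^+(N^+)^{-1}=P^+S^\sigma D,\qquad D=S_0^{-1/2}A_0\in U_0 .
\]
By part (3), near $p$ the function $I$ is thus a linear combination of inner integrals and of terms $e^{-q_b}H_b^\sigma$ in which $\Im q_b$ is finite. These factors $e^{-q_b}$ are definable in $\Rae$ on an open set that contains $p$.

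The same is true of the inner integrals. The factor $e^{-\psi}$ at an initial point is definable, since $\Im\psi$ is finite there. After removing it, a path in a core contributes a monomial times a restricted analytic function. In an inner neck, $\lambda_vz^{-n}$ is holomorphic. So by~\eqref{eqn:neck} the integrand is a monomial times
\[
z^{-\rho}\big(g_1(x,z)+g_2(x,z')\big)\,\frac{dz}z,
\]
with $g_1$, $g_2$ and $\rho$ holomorphic, and with $\rho$ real on $\Sigma_\RR$. Integrate term by term. All but at most one of the denominators $j-\rho$ are bounded away from $0$, and these terms sum to $z^{-\rho}$ times a restricted analytic function. The remaining term is a multiple of $(z^{j-\rho}-1)/(j-\rho)$, which is definable because $\rho$ is real and $\arg z$ is bounded. Hence $\Re I$ and $\Im I$ lie in $\cF_n$.

\smallskip
\emph{Step 2.} Suppose that $f\in(\cF_n)^n$ has infinitely many nonsingular zeros. Then it has one, $p$, in $\MM^n\smallsetminus\RR^n$. Let $z$ list $p$, the $\xi^i(p)$ and the values of the $h_i$ from~\eqref{eqn:local}.

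Choose a basis $b\subseteq z$ for definable closure in $\Rae$. By~\cite{DMM}, definable functions are piecewise compositions of $\Ran$-definable functions, $\exp$ and $\log$. So after enlarging $z$, we have $z=Z(b)$, where $Z$ is analytic near $b$, and each coordinate outside $b$ is obtained from earlier ones by one such operation. This involves finitely many relations $z_j=\exp z_i$.

Choose a basis $\zeta_1,\dots,\zeta_{r'}$ of the $\QQ$-span of these $z_i$, such that $\zeta_{r+1},\dots,\zeta_{r'}$ span its finite elements. If $r>0$, let $\zeta_1$ have the least order of magnitude among the infinite elements. Add the $\zeta_j$ and $e^{\zeta_j}$ to $z$; they are semialgebraic functions of it. If $r>0$, then $\zeta_1,e^{\zeta_1},\dots,e^{\zeta_r}$ have independent valuations, since $\log|\zeta_1|$ is infinite and negligible compared with $\zeta_1$. If $r=0$, add to $z$ a nonzero infinitesimal from $\RR(p)$. In both cases Proposition~\ref{prop:valuation} gives $\dim L\ge r+1$.

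Hence some nonzero $v\in L$ satisfies $de^{\zeta_j}=e^{\zeta_j}d\zeta_j$ for $j\le r$. For $j>r$ this is automatic, since the restricted exponential is definable in $\Ran$. So $v$ satisfies the differentials of all the relations $z_j=\exp z_i$. By induction on the coordinates, $v$ is tangent to the graph of $Z$. Since $b$ is generic, $v$ then satisfies the differential of every $\Rae$-definable analytic relation that holds at $z$.

The $p$-component of $v$ is nonzero. Otherwise its $\xi$-components and $h$-components would vanish, and so would $v$. By~\eqref{eqn:local}, this component lies in the kernel of $df$ at $p$, a contradiction. Theorem~\ref{thm:Lion} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classical}]
Integrals of positive functions $e^{R(t)}\prod_i|t-t_i|^{s_i}$ over compact real intervals that avoid the singularities are definable in $\Rhyp$, because $\Im\psi=0$. Improper integrals are limits of these, and so are definable wherever they converge. In particular $\Gamma$ is definable on $(0,\infty)$. On the stated domains, the classical integral representations, such as~\eqref{eqn:Euler}, express each listed function through such integrals and real powers.
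\end{proof}

\section{The oscillating case}
\label{sec:oscillating}

In this section, we drop the bound on $\Im\psi$, and reduce to the nonoscillating case by cutting the path into trajectories.

\begin{proof}[Proof of Theorem~\ref{thm:oscillating}]
By Lemma~\ref{lemma:models} and compactness, $E$ has a finite definable partition such that each part maps into the set $\Sigma_\RR$ of one model. It suffices to treat one part, extending the resulting $f_j$ by zero. By Proposition~\ref{prop:sweep}(3), $\gamma_y$ is an integer combination of inner paths and paths $R_b$, drawn from finitely many classes.

These paths can be chosen in families definable in $\Rae$. This is clear for inner paths and arcs. The trajectory in $R_b$ winds boundedly, so it lies in a fixed finite union of simply connected definable pieces of the universal cover. On each piece $\psi$ is definable. The trajectory is an interval in a connected component of a level set of $\Im\psi$, and connected components in a definable family are uniformly definable. Hence the trajectories form a definable family. After a further partition, their classes and the coefficients are constant.

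On each of these paths, $\Im\psi$ stays within a bounded distance of its value at the initial point $t_j$. By the definition of $\Rhyp$, the integral of $e^{\psi(t_j)-\psi}dt$ along the path is therefore definable in $\Rhyp$. If the path tends to a pole, we apply this to its compact subpaths and take the limit. Let $f_j$ be this integral, multiplied by its coefficient and by $e^{-\Re\psi(t_j)}$, and let $\theta_j=-\Im\psi(t_j)$. Then $I=\sum_je^{i\theta_j}f_j$.
\end{proof}

\begin{thebibliography}{BCGGM}

\bibitem[BCGGM]{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \emph{The moduli space of multi-scale differentials}, arXiv:1910.13492.

\bibitem[BM]{BM} B. Bakker and S. Mullane, \emph{Definable structures on flat bundles}, arXiv:2201.02144.

\bibitem[BFM1]{BFM} C. Berkesch Zamaere, J. Forsg{\aa}rd and L. F. Matusevich, \emph{On the parametric behavior of $A$-hypergeometric series}, Trans. Amer. Math. Soc. \textbf{370} (2018).

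\bibitem[BFM2]{BFM2} C. Berkesch Zamaere, J. Forsg{\aa}rd and L. F. Matusevich, \emph{Hypergeometric functions for projective toric curves}, Adv. Math. \textbf{300} (2016).

\bibitem[BKKP]{BKKP} G. Binyamini, A. Kiro, G. Kozma and J. Pila, \emph{Counting Bessel zeros and applications}, arXiv:2610.28477.

\bibitem[Bo]{Bo} A. Borel, \emph{Linear algebraic groups}, second edition, Springer, 1991.

\bibitem[CCRS]{CCRS} R. Cluckers, G. Comte, J.-P. Rolin and T. Servi, \emph{Mellin transforms of power-constructible functions}, Adv. Math. (2024).

\bibitem[CLR]{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. \textbf{44} (2000).

\bibitem[DD]{DD} J. Denef and L. van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. \textbf{128} (1988).

\bibitem[D]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.

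\bibitem[DMM]{DMM} L. van den Dries, A. Macintyre and D. Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. \textbf{140} (1994).

\bibitem[DM]{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. \textbf{85} (1994).

\bibitem[DS]{DS} L. van den Dries and P. Speissegger, \emph{The field of reals with multisummable series and the exponential function}, Proc. London Math. Soc. \textbf{81} (2000).

\bibitem[Ec]{Ec} J. \'Ecalle, \emph{Introduction aux fonctions analysables et preuve constructive de la conjecture de Dulac}, Hermann, 1992.

\bibitem[EK]{EK} H. Esnault and M. Kerz, \emph{Algebraic flat connections and o-minimality}, arXiv:2506.07498.

\bibitem[Il]{Il} Yu. S. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.

\bibitem[Im]{Im} G. K. Immink, \emph{Accelero-summation of the formal solutions of nonlinear difference equations}, Ann. Inst. Fourier \textbf{61} (2011).

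\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem[Li]{Li} J.-M. Lion, \emph{Finitude simple et structures o-minimales}, J. Symbolic Logic \textbf{67} (2002).

\bibitem[MlR]{MR} B. Malgrange and J.-P. Ramis, \emph{Fonctions multisommables}, Ann. Inst. Fourier \textbf{42} (1992).

\bibitem[MrR]{MaR} J. Martinet and J.-P. Ramis, \emph{Elementary acceleration and multisummability I}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{54} (1991).

\bibitem[PS]{PS} A. Padgett and P. Speissegger, \emph{Definability of complex functions in o-minimal structures}, arXiv:2506.15119.

\bibitem[RSS]{RSS} J.-P. Rolin, F. Sanz and R. Sch\"afke, \emph{Quasi-analytic solutions of analytic ordinary differential equations and o-minimal structures}, Proc. London Math. Soc. \textbf{95} (2007).

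\bibitem[RSW]{RSW} J.-P. Rolin, P. Speissegger and A. J. Wilkie, \emph{Quasianalytic Denjoy--Carleman classes and o-minimality}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem[Sp]{Sp} P. Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. \textbf{508} (1999).

\bibitem[Tr]{Tr} \emph{A transexponential o-minimal structure}, arXiv:2612.33644.

\bibitem[W1]{W1} A. J. Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996).

\bibitem[W2]{W2} A. J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. \textbf{5} (1999).

\bibitem[Z]{Z} O. Zariski, \emph{Local uniformization on algebraic varieties}, Ann. of Math. \textbf{41} (1940).

\end{thebibliography}
\end{document}
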